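\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Quasisymmetric parametrizations of metric manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize, in every dimension $n\geq 2$, the metric spaces which are quasisymmetric to a given closed Riemannian manifold. They are those which can be smoothed at all scales in such a way that the dilatation between different scales is bounded in the mean. No smallness is required, and the exponent of integrability is optimal for $n\geq3$. As applications, we extend the parametrization theorem of Bonk and Kleiner to Ahlfors regular spaces of any dimension with an increasing smoothing, and we show that a Hadamard manifold of bounded geometry, curvature at most $-1$, and minimal volume growth is quasi-isometric to real hyperbolic space.
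\end{abstract}

\maketitle

\section{Introduction and statement of main results}

Every Riemannian surface is locally conformally flat, and much of this fact survives for non-smooth metrics. Bonk--Kleiner \cite{BK02} proved that Ahlfors $2$-regular, linearly locally connected metric $2$-spheres are quasisymmetric to $S^2$. They also characterized all quasisymmetric $2$-spheres, fractal ones included, by modulus estimates for discrete approximations; see also \cite{Can94}, \cite{Nta25}. Lytchak--Wenger \cite{LW20} showed that in the Ahlfors regular case one can first construct a homeomorphism of finite energy and then make it quasisymmetric by minimizing the energy. For surfaces of finite area see \cite{Raj17}, \cite{NR23}.

In dimension $n\geq 3$ there is no uniformization theorem to start from, and it is a long-standing problem to decide which metric $n$-spheres are quasisymmetric to $S^n$, see \cite{HS97}, \cite{Hei07}. Semmes \cite{Sem96} showed that Ahlfors $n$-regularity and linear local contractibility do not suffice, and further examples were given in \cite{HW10}, \cite{PW14}. In the positive direction, Huang--Bian--Li \cite{HBL26} recently constructed quasisymmetric parametrizations of chord-arc hypersurfaces with sufficiently small constant.

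Our aim is to give a necessary and sufficient condition which is valid in all dimensions and involves no smallness. As in \cite{LW20}, the principle is that an energy bound can be improved to a pointwise bound. Throughout, $M$ is a closed, connected, smooth manifold of dimension $n\geq2$. The terms \emph{tame} and \emph{close} are defined in Section~\ref{sec:prelims}. Roughly, a Riemannian metric is tame if it has bounded geometry, and two metrics are close if they are comparable up to first derivatives.

\begin{defn}\label{def:smoothing}
A smoothing on $M$ of a metric space $X$ consists of an identification of $X$ with $M$ by a homeomorphism and of smooth Riemannian metrics $h_0,h_1,\dots$ on $M$ such that, for some $\Lambda\geq1$ and $a\in(0,1)$ and for all $k$ and $x$:
\begin{enumerate}
\item $h_k$ is $\Lambda$-tame.
\item $h_{k+1}\geq 4h_k$, and $h_{k+1}$ is $\Lambda$-close to $h_k$.
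\item $B_X(x,a^k/\Lambda)\subset B_k(x,1)\subset B_X(x,\Lambda a^k)$, where $B_k$ denotes balls of $h_k$.
\end{enumerate}
\end{defn}

Thus $(M,h_k)$ is a smooth picture of $X$ at scale $a^k$, magnified to unit size. Let $K(g,g')$ be the pointwise outer dilatation $|D\id|^n/\det D\id$ of the identity $(M,g)\to(M,g')$, and set
$$K_k(x):=\sup_{l\geq k}\ \sup_{B_l(x,1)}K(h_l,h_k).$$
We say that the smoothing has \emph{bounded mean dilatation} if
\begin{equation}\label{eq:mean}
\sup_{k,x}\int_{B_k(x,1)}K_k\,d\vol_{h_k}<\infty .
\end{equation}
Notice that $K(h_l,h_k)\,d\vol_{h_k}$ is the $n$-energy density of the identity from $(M,h_l)$ to $(M,h_k)$. So \eqref{eq:mean} is a scale-invariant bound on the conformal energy, in which the fine scale may vary from point to point. Our main result is:

\begin{thm}\label{thm:main}
A metric space is quasisymmetric to the closed Riemannian manifold $M$ if and only if it admits a smoothing on $M$ of bounded mean dilatation.
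\end{thm}

Necessity is elementary; compare the approximation results in \cite{Nta25}, \cite{Cat25}. The content of the theorem is the sufficiency. The given identification of $X$ with $M$ need not be quasisymmetric, and a new homeomorphism has to be constructed. For $n\geq3$, the $L^1$-bound in \eqref{eq:mean} cannot be replaced by a weak $L^1$-bound, hence not by an $L^p$-bound with $p<1$, see Example~\ref{ex:sharp}.

For increasing smoothings, condition \eqref{eq:mean} follows from a volume bound. This gives a version of the Bonk--Kleiner theorem in all dimensions.

\begin{thm}\label{thm:regular}
Let $X$ be an Ahlfors $n$-regular metric space with a smoothing on $M$. Suppose that the metrics $g_k:=a^{2k}h_k$ increase or, more generally, that $g_k\leq Cg_l$ for some $C$ and all $k\leq l$. Then $X$ is quasisymmetric to $M$.
\end{thm}

The conclusion cannot be improved to biLipschitz equivalence, as Bishop's $A_1$-weight \cite{Bis07} shows already for $n=2$. Increasing smoothings arise naturally from upper curvature bounds. Recall that in an $(n+1)$-dimensional Hadamard manifold of curvature at most $-1$ the volume of balls grows at least like $e^{nr}$.

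\begin{thm}\label{thm:hadamard}
Let $Y$ be an $(n+1)$-dimensional Hadamard manifold of sectional curvature at most $-1$ whose curvature tensor is bounded together with its covariant derivative. Suppose that $\vol B(y,r)\leq Ce^{Qr}$ for all $y\in Y$ and $r>0$.
\begin{enumerate}
\item If $Q=n$ then $\partial_\infty Y$ is quasisymmetric to $S^n$, and $Y$ is quasi-isometric to $\mathbb H^{n+1}$.
\item For every integer $m>Q$ the boundary $\partial_\infty Y$ embeds quasisymmetrically into $S^m$, and $Y$ embeds quasi-isometrically into $\mathbb H^{m+1}$.
\end{enumerate}
\end{thm}

In contrast to rigidity theorems such as \cite{BK02b}, no group action is assumed. All the results above will be deduced from the following substitute for the uniformization theorem. Here, $H(g,g')$ is the linear dilatation of the identity $(M,g)\to(M,g')$.

\begin{thm}\label{thm:qc}
Let $(h_k)$ be a smoothing of bounded mean dilatation and let $\delta>0$. Then there exist $C$ and biLipschitz homeomorphisms $F_N\colon M\to M$, $N\geq0$, which move points by at most $\delta$ with respect to $h_0$ and satisfy $H(h_N,F_N^*h_0)\leq C$ almost everywhere.
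\end{thm}

We now outline the proof. A stopping time argument replaces $h_0,\dots,h_N$ by a sequence of metrics in which each conformal structure differs from the previous one by a bounded amount, and only on a thin set. These sets are nested, and we must prevent the dilatation from accumulating on them. Proposition~\ref{prop:reduce} removes dilatation from a thin set at a bounded cost elsewhere. Its proof follows the scheme of \cite{HBL26}, where almost conformal maps are corrected either by a rank-one oscillation or by a vector field of positive divergence on the thin set. Smoothing at a variable scale determined by stopping times is also used there.

This correction alone requires the thin sets to be extremely small compared with the dilatation. Our hypothesis only makes them small enough to fit into the available volume after the dilatation has been undone. The main new ingredient, Theorem~\ref{thm:transfer}, is a correction which uses no more than this volume, up to a dimensional factor. It rests on a Nash--Kuiper construction in codimension zero, in which the holes of the thin set play the role of the normal direction. We apply it from fine to coarse scales, so that the change of metric to be realized is always smooth. The remaining errors do not depend on the dilatation and are removed in a second pass, from coarse to fine scales.

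Our criterion is less elementary than that of \cite{BK02}, since it asks for a smoothing, and this already forces $X$ to be bi-H\"older equivalent to $M$. We also leave open:

\begin{quest}
Does Theorem~\ref{thm:main} remain true if the supremum over $l$ in the definition of $K_k$ is taken outside the integral in \eqref{eq:mean}?
\end{quest}

Section~\ref{sec:prelims} fixes notation and describes thin sets by means of weights. Section~\ref{sec:fields} provides the vector fields used in both corrections, and the corrections are carried out in Sections~\ref{sec:nash} and~\ref{sec:reduce}. The stopping time argument is given in Section~\ref{sec:stopping}. The theorems stated above are proved in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelims}

\subsection{Basic definitions and notation}
Balls are open, and the positive constants $C$ and $c$ may change from line to line. We write $(u\otimes v)x=\langle v,x\rangle u$. Let $g,g'$ be Riemannian metrics and let $\sigma_1\geq\dots\geq\sigma_n$ be the singular values of the identity from $g$ to $g'$ at a point. Then
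$$K(g,g')=\frac{\sigma_1^n}{\sigma_1\cdots\sigma_n}\quad\text{and}\quad H(g,g')=\frac{\sigma_1}{\sigma_n}.$$
Both quantities are submultiplicative and depend only on the conformal classes. Moreover, $H$ is symmetric and $H\leq K$.

Let $\Gamma(g',g):=\nabla^{g'}-\nabla^g$ be the difference of the Levi-Civita connections. This tensor is additive along chains of metrics, and its trace is the differential of $\log(d\vol_{g'}/d\vol_g)$. In operator norms,
\begin{equation}\label{eq:gamma}
|\nabla^gg'|_g\leq2|\Gamma(g',g)|_g\,|g'|_g\quad\text{and}\quad|\Theta|_g\leq\sigma_1\,H(g,g')\,|\Theta|_{g'}
\end{equation}
for every $(1,2)$-tensor $\Theta$. We call $g'$ \emph{$\Lambda$-close} to $g$ if $\Lambda^{-2}g\leq g'\leq\Lambda^2g$ and $|\Gamma(g',g)|_g\leq\Lambda$.

A complete metric $g$ is \emph{$\Lambda$-tame} if every point is the center of a chart, defined on the Euclidean ball of radius $1/\Lambda$, in which $g$ is $\Lambda$-close to the Euclidean metric. After a linear change of coordinates the chart is isometric at its center, and we then call it \emph{normalized}. Two-sided curvature bounds and a lower bound on the injectivity radius imply tameness \cite{JK82}. For a tame metric, balls of radius $r\leq10$ have volume comparable to $r^n$, and the volume of larger balls grows at most exponentially.

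\subsection{Quasisymmetric maps and modulus}
A homeomorphism $f$ between metric spaces is \emph{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that $d(x,y)\leq t\,d(x,z)$ implies $d(fx,fy)\leq\eta(t)\,d(fx,fz)$. Between connected doubling spaces it suffices to have such a bound for $t=1$, see \cite[Theorem 10.19]{Hei01}. A space is \emph{Ahlfors $n$-regular} if its balls of radius $r$, up to the diameter, have Hausdorff $n$-measure comparable to $r^n$.

The \emph{modulus} of a curve family in a Riemannian $n$-manifold is the infimum of $\int\varrho^n$ over all Borel functions $\varrho\geq0$ whose integral along each curve is at least $1$. A biLipschitz map of linear dilatation at most $C$ changes the modulus by a factor of at most $C^{n-1}$. A closed connected Riemannian manifold has the Loewner property \cite{HK98}, \cite[Chapter 9]{Hei01}: if $E,F$ are disjoint non-degenerate continua with $\dist(E,F)\leq t\min\{\diam E,\diam F\}$, then the modulus of the curves joining them has a positive lower bound depending only on $t$ and the manifold.

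\subsection{Weights and thin sets}\label{sec:weights}
Let $g$ be a $\Lambda$-tame metric on $M$ or the Euclidean metric on $\R^n$. A \emph{weight} is a Borel function $w\geq0$ whose integral over every unit ball is at most $1$. A ball of radius at most $1$ is \emph{$t$-heavy} if the mean of $w$ over it exceeds $t$. Let $\Omega_t=\Omega_t(w)$ be the union of the $t$-heavy balls, and let $r_t$ be the distance to the complement of $\Omega_t$. Heavy balls have radius at most $Ct^{-1/n}$, and $w\leq t$ almost everywhere outside $\Omega_t$.

\begin{lem}\label{lem:thin}
There exist $t_*$ and $C$, depending only on $n$ and $\Lambda$, such that for $t'\geq t\geq t_*$ and $x\in\Omega_t$ we have $r_t(x)\leq Ct^{-1/n}\leq 1/10$ and
$$\vol\big(\Omega_{t'}\cap B(x,r_t(x))\big)\leq C\frac t{t'}\,r_t(x)^n,\qquad r_{t'}(x)\leq C\Big(\frac t{t'}\Big)^{1/n}r_t(x).$$
\end{lem}

\begin{proof}
Vitali's covering lemma gives $\vol(\Omega_t\cap B(x,1))\leq C/t$, hence the first bound. For the others we may assume that $t'/t$ is large. Set $r=r_t(x)$. No ball centered at $x$ of radius greater than $r$ is $t$-heavy. If a $t'$-heavy ball of radius $r'\geq r$ met $B(x,r)$, then $B(x,3r')$ would be $t$-heavy. So the $t'$-heavy balls meeting $B(x,r)$ lie in $B(x,3r)$, where $w$ has integral at most $Ctr^n$. Vitali's lemma gives the volume bound. The last bound follows from it, since $B(x,r_{t'}(x))\subset\Omega_{t'}\cap B(x,r)$.
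\end{proof}

All levels will tacitly be at least $t_*$.

\begin{defn}
A Riemannian metric $\gamma$ is $T$-regular if it is defined and smooth on $\Omega_T$ and satisfies $|\Gamma(\gamma,g)|_g\leq1/r_T$ there. A biLipschitz homeomorphism $\varphi$ is $T$-regular if it is smooth on $\Omega_T$ and $\varphi^*g$ is $T$-regular.
\end{defn}

We will use the following three facts without further comment. Firstly, by Lemma~\ref{lem:thin}, a bound $|\Gamma(\gamma,g)|_g\leq A/r_T$ on $\Omega_T$ implies $T'$-regularity for some $T'$ depending only on $n,\Lambda,A,T$. In particular, for a map with a given biLipschitz constant, regularity amounts to a bound $|D^2\varphi|\leq A/r_T$ in charts, up to a change of level.

Secondly, if $\varphi$ is biLipschitz and $w'=w\circ\varphi^{-1}$, then the image of a $Ct$-heavy ball lies in a $t$-heavy ball of $w'$, for all large $t$. Thus $\varphi(\Omega_{Ct}(w))\subset\Omega_t(w')$ and $r_{Ct}\leq Cr_t'\circ\varphi$. Multiplying a weight by a constant merely relabels the levels, and for large $t$ the set $\Omega_t$ is determined locally by $w$. Statements about $\R^n$ can therefore be used in the charts of a tame metric, with a controlled change of levels.

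Thirdly, by the chain rule, if $\varphi$ is $T$-regular for $w$ and $\varphi'$ is $T$-regular for a fixed multiple of $w'$, then $\varphi'\circ\varphi$ is $T'$-regular for $w$, with $T'$ controlled by $T$ and the biLipschitz constants.

\section{Vector fields adapted to thin sets}\label{sec:fields}

Let $\PP$ be the compact convex set of symmetric matrices $P$ with $0\leq P\leq I$ and $\tr P\geq1$. In this section we prove:

\begin{prop}\label{prop:field}
For every $\delta\in(0,1)$ there exists $A=A(n,\delta)>1$ with the following property. For every weight on $\R^n$ and every level $t$ there is a $2$-Lipschitz map $v\colon\R^n\to\R^n$ with $|v|\leq\delta r_t$ which is smooth on $\Omega_{At}$ and satisfies
$$\dist(Dv,\PP)\leq\delta\quad\text{and}\quad|D^2v|\leq\delta/r_{At}\quad\text{on }\Omega_{At}.$$
\end{prop}

Statements of this kind belong to the structure theory of small sets, see \cite{ACP10}, \cite{AM16}, \cite{DPR16}, \cite{FK14}, and a field of positive divergence on a small set is used in \cite{HBL26}. We rely on the following lemma. Its proof is a convex envelope argument in the tradition of the Alexandrov--Bakelman--Pucci estimate, for which we claim no novelty.

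\begin{lem}\label{lem:convex}
For every bounded open set $E\subset\R^n$ there exists $u\in C^{1,1}(\R^n)$ with $|\nabla u|\leq C(n)|E|^{1/n}$ and $0\leq D^2u\leq I$ such that $D^2u\in\PP$ almost everywhere on $E$.
\end{lem}

\begin{proof}
We may assume that $E\neq\emptyset$. Let $B(0,R)$ be the ball of volume $2|E|$. By the theorems of Brenier and McCann \cite[Theorems 2.12 and 4.8]{Vil03}, there is a convex $R$-Lipschitz function $U$ on $\R^n$ whose gradient transports $E$ to this ball and whose Alexandrov Hessian has determinant $2$ almost everywhere on $E$. Define
$$u(x):=\sup\sum_i\lambda_i\big(U(x+y_i)-|y_i|^2/2\big),$$
where the supremum is over finite convex combinations with $\sum\lambda_iy_i=0$. Then $u\geq U$, and $u$ is convex and $R$-Lipschitz. Moreover, $f:=|x|^2/2-u$ is the convex envelope of the superlinear function $|x|^2/2-U$. Hence $0\leq D^2u\leq I$.

Let $x\in E$ be a point where $u$ and $U$ are twice differentiable and $\det D^2U=2$. If $u(x)=U(x)$ then $D^2U\leq D^2u\leq I$ at $x$, which is impossible. Thus $x$ is not a contact point of the envelope, and so $f$ is affine on a segment having $x$ in its interior. It follows that $1$ is an eigenvalue of $D^2u(x)$.
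\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:field}]
Let $\eps>0$ be small and set $t'=\eps^{-n}t$. Take a Whitney partition of unity $(\chi_i)$ on $\Omega_t$, subordinate to balls $B_i=B(x_i,r_t(x_i)/2)$. Let $u_i$ be given by Lemma~\ref{lem:convex} for $\Omega_{t'}\cap B_i$, and set $v_0:=\sum\chi_i\nabla u_i$. By Lemma~\ref{lem:thin},
$$|v_0|\leq C\eps r_t\quad\text{and}\quad Dv_0=\sum\chi_iD^2u_i+O(\eps).$$
Thus $v_0$ is $(1+C\eps)$-Lipschitz on $\R^n$, and $\dist(Dv_0,\PP)\leq C\eps$ almost everywhere on $\Omega_{t'}$.

Now take a Whitney partition $(\chi_j')$ on $\Omega_{t'}$ with centers $x_j'$, and mollifiers $\zeta_j$ of radius $\eps r_{t'}(x'_j)$. Set $v:=\sum\chi_j'\,(v_0*\zeta_j)$ on $\Omega_{t'}$ and $v:=v_0$ elsewhere. On $\Omega_{t'}$ we have
$$|v-v_0|\leq C\eps r_{t'},\qquad Dv=\sum\chi_j'\,(Dv_0*\zeta_j)+O(\eps),\qquad|D^2v|\leq\frac C{\eps r_{t'}}.$$
Since $\PP$ is convex, the proposition follows from Lemma~\ref{lem:thin} by choosing first $\eps$ small and then $A\geq\eps^{-n}$ large.
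\end{proof}

\section{Stretching thin sets}\label{sec:nash}

We next stretch most of a thin set by a prescribed linear map, while controlling the stretching on most of the remaining mass of the weight. It is essential that $L$ below does not depend on $\eta$.

\begin{prop}\label{prop:stretch}
For every $\Lambda'\geq1$ there exists $L=L(n,\Lambda')$, and for every small $\eta>0$ there exists $T=T(n,\Lambda',\eta)$, with the following property. Let $A$ be a symmetric matrix with $I\leq A\leq\Lambda'I$, let $U\subset\R^n$ be open, and let $w\geq0$ satisfy $\int_{\R^n}w\leq1$. Then there are an $L$-biLipschitz, $T$-regular homeomorphism $\varphi$ of $\R^n$, equal to the identity outside $U\cap\Omega_{1/\eta}$, and a Borel set $Z$ with $\int_Zw\leq\eta$ such that, for almost every $x\notin Z$ and all $\xi\in\R^n$:
\begin{enumerate}
\item $|D\varphi(x)\xi|\leq2|A\xi|$.
\item If $x\in\Omega_T$ and $B(x,\eta)\subset U$ then $|D\varphi(x)\xi|\geq|A\xi|/2$.
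\end{enumerate}
\end{prop}

As in the work of Nash and Kuiper \cite{Nas54}, \cite{Kui55}, the map is built from small corrugations.

\begin{lem}\label{lem:corrugation}
There exist $C,s_0>0$ depending only on $n$, and for $s\in(0,s_0)$ and small $\eta>0$ there exists $T=T(n,s,\eta)$, with the following property. Let $U$ and $w$ be as above and let $e\in\R^n$ with $|e|\leq1$. Then there are a $T$-regular homeomorphism $\varphi$ and a Borel set $Z$ with $\int_Zw\leq\eta$ such that $\varphi-\id$ is $Cs$-Lipschitz and vanishes outside $U\cap\Omega_{1/\eta}$, and at almost every $x\notin Z$ either $D\varphi=I$ or
\begin{equation}\label{eq:corrugation}
|D\varphi^{\top}D\varphi-I-s^2e\otimes e|\leq Cs^3.
\end{equation}
Moreover, \eqref{eq:corrugation} holds at almost every $x\in\Omega_T\setminus Z$ with $B(x,\eta)\subset U$.
\end{lem}

\begin{proof}
Implicit constants depend only on $n$. Let $q\in\mathbb N$ be large and $\beta>0$ small, to be chosen in terms of $n,s,\eta$. Set $\omega:=\beta^{-1}s^{-3}$ and $\delta:=s^3/\omega$. Choose $t_0\geq1/\eta$ so large that $\sqrt n\,r_{t_0}<\eta$. Set $t_i:=A(n,\delta)^it_0$, and for $1\leq i\leq2^q$ let $v_i$ be given by Proposition~\ref{prop:field} at level $t_{i-1}$.

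We first find a very small field whose derivative is mostly close to a slowly varying matrix. The argument is modelled on James' description of super-reflexivity by convex blocks \cite{Jam72}. The matrices $Dv_i$ are bounded in the Hilbert space $L^2(w\,dx)$, and their averages over the dyadic subintervals of $\{1,\dots,2^q\}$ form a martingale of length $q$. By orthogonality of its increments, there is a dyadic interval such that the averages $V$ and $V'$ of the $v_i$ over its first and second half satisfy
$$\int|DV-DV'|^2\,w\,dx\leq C/q.$$
For large $q$, the set $Z_1:=\{|DV-DV'|>s^2\}$ thus has $w$-mass at most $\eta/2$. Let $t:=t_k$, where $k$ is the last index of the first half. Then
\begin{equation}\label{eq:blocks}
|V'|\leq\delta r_t,\qquad\dist(DV,\PP)\leq\delta,\qquad|D^2V|\leq\delta/r_t\qquad\text{on }\Omega_t.
\end{equation}

Decompose $\Omega_t$ into the maximal cubes $Q$ of a translated dyadic grid for which $3Q\subset\Omega_t$. The side length $\ell$ of $Q$ satisfies $\ell\leq r_t\leq C\ell$ on $Q$. For a given $x\in\Omega_t$, only boundedly many values of $\ell$ are therefore possible. If the translation is uniformly distributed in $[0,1]^n$, then $x$ lies in $Z_2:=\bigcup_Q(Q\setminus(1-\beta)Q)$ with probability at most $C\beta$. We can thus fix $\beta$ and the grid so that $Z_2$ has $w$-mass at most $\eta/2$. Set $Z:=Z_1\cup Z_2$.

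We let $\varphi$ be the identity outside the cubes contained in $U$. Fix such a cube $Q$. By \eqref{eq:blocks}, there is $P\in\PP$ with $DV=P+O(\delta)$ on $Q$. Let $\nu$ be a unit eigenvector of $P$ with eigenvalue $\lambda\geq1/n$, and set $f:=\langle V',\nu\rangle/\lambda$. On $Q$ we have $|f|\leq C\delta\ell$ and $|\nabla f|\leq C$, and $\nabla f=\nu+O(s^2)$ outside $Z_1$. Define periodic functions
\begin{align*}
p(\theta)&:=\sqrt2\,s\sin\theta\;\nu-\tfrac14s^2\sin2\theta\;e,\\
b(\theta)&:=-\sqrt2\,s\cos\theta\;e+s^2\cos^2\theta\,\big(2\langle\nu,e\rangle e-|e|^2\nu\big).
\end{align*}
Let $\chi$ be a cutoff supported in the interior of $Q$, equal to $1$ on $(1-\beta)Q$, with $|D^j\chi|\leq C(\beta\ell)^{-j}$ for $j=1,2$. On $Q$ set
$$\varphi(x):=x+\chi(x)\Big(\frac\ell\omega\,p(\theta)+f(x)\,b(\theta)\Big),\qquad\theta=\frac\omega\ell\langle e,x\rangle.$$
By the choice of $\omega$ and $\delta$,
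$$D\varphi=I+\chi\,\big(p'(\theta)\otimes e+b(\theta)\otimes\nabla f\big)+O(s^3).$$
Thus $\varphi-\id$ is $Cs$-Lipschitz on $\R^n$, and $\varphi$ is a homeomorphism if $s_0$ is small. On $Q\setminus Z$ we obtain $D\varphi=I+sX+s^2Y+O(s^3)$, where
\begin{align*}
X&=\sqrt2\cos\theta\,(\nu\otimes e-e\otimes\nu),\\
Y&=-\tfrac12\cos2\theta\;e\otimes e+\cos^2\theta\,\big(2\langle\nu,e\rangle e-|e|^2\nu\big)\otimes\nu.
\end{align*}
The matrix $X$ is skew-symmetric and
$$X^\top X=2\cos^2\theta\,\big(e\otimes e+|e|^2\nu\otimes\nu-\langle\nu,e\rangle(\nu\otimes e+e\otimes\nu)\big).$$
Hence $X^\top X+Y+Y^\top=e\otimes e$, which proves \eqref{eq:corrugation} on $Q\setminus Z$. If $x\in\Omega_t$ and $B(x,\eta)\subset U$, then the cube containing $x$ lies in $U$. Finally, with $t'=t_{2^q}$, the map $\varphi$ is smooth on $\Omega_{t'}$ and satisfies $|D^2\varphi|\leq C(n,s,\eta)/r_{t'}$ there. So it is $T$-regular for a suitable $T\geq t'$.
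\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stretch}]
Using the eigenvectors of $A$, write $A=A_m\cdots A_1$ with $A_i=(I+s^2e_i\otimes e_i)^{1/2}$, where $|e_i|\leq1$ and $m\leq C(n,\Lambda')s^{-2}$. Fix $s=s(n,\Lambda')$ so small that $(1+Cs^3)^m\leq2$ and $(1-Cs^3)^m\geq1/2$. Set $B_0:=I$ and $B_i:=A_i\cdots A_1$.

We construct maps $\varphi_m,\dots,\varphi_1$ in this order. Suppose that $\varphi_m,\dots,\varphi_{i+1}$ are given and set $f_i:=B_{i-1}\circ\varphi_{i+1}\circ\dots\circ\varphi_m$. Apply Lemma~\ref{lem:corrugation}, with a small $\eta'$ in place of $\eta$, to $e_i$, the set $B_{i-1}U$, and the weight $c\,w\circ f_i^{-1}$. Call the resulting map $\tilde\varphi_i$ and set $\varphi_i:=B_{i-1}^{-1}\circ\tilde\varphi_i\circ B_{i-1}$. All these maps and their compositions have biLipschitz constants bounded in terms of $n$ and $\Lambda'$, so the normalizing factor $c$ can be taken to depend only on these.

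Let $\varphi:=\varphi_1\circ\dots\circ\varphi_m$, and let $Z$ be the union of the preimages under the $f_i$ of the exceptional sets. For small $\eta'$ and large $T$, the facts from Section~\ref{sec:weights} show that $\int_Zw\leq\eta$, that each $\varphi_i$ is the identity outside $U\cap\Omega_{1/\eta}$, and that $\varphi$ is $T$-regular. Along the orbit of almost every $x\notin Z$ we have
$$|B_{i-1}D\varphi_i\,\xi|\leq(1+Cs^3)|B_i\xi|.$$
If $x\in\Omega_T$ and $B(x,\eta)\subset U$, then each $f_i(x)$ satisfies the last hypothesis of the lemma, and so also $|B_{i-1}D\varphi_i\,\xi|\geq(1-Cs^3)|B_i\xi|$. Multiplying these estimates proves (i) and (ii).
\end{proof}

\section{Removing dilatation from thin sets}\label{sec:reduce}

In this section $g$ is a $\Lambda$-tame metric on $M$ and $w$ is a weight on $(M,g)$. We prove the following theorem, in which $H_0$ is a constant depending only on $n$.

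\begin{thm}\label{thm:transfer}
For every $\Lambda'\geq 1$ there exists $L=L(n,\Lambda,\Lambda')$, and for every $\delta>0$ there exists $T=T(n,\Lambda,\Lambda',\delta)$, with the following property. If $\bar g\leq g$ is a smooth metric which is $\Lambda'$-close to $g$, then there is an $L$-biLipschitz homeomorphism $\Phi$ of $(M,g)$ such that:
\begin{enumerate}
\item $\Phi$ moves points by less than $\delta$ and is the identity outside the $\delta$-neighborhood of $\{w>0\}$.
\item $\Phi$ is smooth on $\Omega_T$, the metric $\Phi^*\bar g$ is $T$-regular, and $H(g,\Phi^*\bar g)\leq H_0$ on $\Omega_T$.
\item $\int_Bw\,d\vol_{\Phi^*\bar g}\leq4^n$ for every unit ball $B$ of $(M,g)$.
\end{enumerate}
\end{thm}

The exceptional set of Proposition~\ref{prop:stretch} will be treated by the next result. It gives no control on the conformal factor beyond a biLipschitz bound, but it applies at every point.

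\begin{prop}\label{prop:reduce}
For every $\Lambda'\geq1$ there exists $L=L(n,\Lambda')$, and for every level $T$ there exists $T'=T'(n,\Lambda,\Lambda',T)\geq T$, with the following property. Let $\gamma$ be a $T$-regular metric with $H(g,\gamma)\leq\Lambda'$ on $\Omega_T$. Then there is an $L$-biLipschitz homeomorphism $\psi$ of $(M,g)$, smooth on $\Omega_{T'}$ and equal to the identity outside $\Omega_T\cap\{H(g,\gamma)\geq10\}$, such that $\psi^*\gamma$ is $T'$-regular and $H(g,\psi^*\gamma)\leq H_0$ on $\Omega_{T'}$.
\end{prop}

We first show how the theorem follows.

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Let $(z_i)$ be a maximal $\varrho$-separated set, where $\varrho=\varrho(n,\Lambda,\Lambda')$ is small. After a linear change of the chart at $z_i$, the norms of $\bar g$ and $g$ agree on $B(z_i,4\varrho)$, up to a factor $6/5$, with $|\cdot|$ and $|A_i\cdot|$, where $I\leq A_i\leq\Lambda'I$. Given a small $\eta>0$, choose $\varrho_i\in[\varrho,2\varrho]$ so that the shell $\{|\dist(z_i,\cdot)-\varrho_i|\leq\eta\}$ has $w$-mass at most $2\eta/\varrho$. The open sets
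$$U_i:=B(z_i,\varrho_i)\setminus\bigcup_{j<i}\overline{B(z_j,\varrho_j)}$$
are disjoint, and every point outside the shells is the center of an $\eta$-ball contained in one of them.

In the $i$-th chart, apply Proposition~\ref{prop:stretch} with parameter $\eta/2\Lambda'$ to $A_i$, $U_i$, and a fixed multiple of $w|_{B(z_i,4\varrho)}$. The resulting maps combine to a homeomorphism $\varphi$ of $M$ whose biLipschitz constant does not depend on $\eta$. It is the identity outside $\Omega_{c/\eta}$. Let $Z$ be the union of the shells and the exceptional sets. Its $w$-mass in any unit ball is at most $C\eta$, where $C=C(n,\Lambda,\Lambda')$. For a suitable $T_1\geq c/\eta$, the map $\varphi$ is smooth on $\Omega_{T_1}$, the metric $\gamma:=\varphi^*\bar g$ is $T_1$-regular, and almost everywhere
$$\gamma\leq9g\ \text{ on }M\setminus Z\quad\text{and}\quad\gamma\geq g/9\ \text{ on }\Omega_{T_1}\setminus Z.$$

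Let $\psi$ be given by Proposition~\ref{prop:reduce} for $\gamma$, and set $\Phi:=\varphi\circ\psi$. Then (ii) holds, and the biLipschitz constant $L$ of $\Phi$ does not depend on $\eta$. Since $H(g,\gamma)\leq9$ almost everywhere on $\Omega_{T_1}\setminus Z$, we have $\Phi^*\bar g=\gamma$ almost everywhere outside $Z$. The integral in (iii) is therefore at most $3^n+CL^n\eta$. Finally, $\Phi$ is the identity outside $\Omega_{c/\eta}$ and hence moves points by at most $(L+1)r_{c/\eta}\leq CL\eta^{1/n}$. So (i) and (iii) hold if $\eta$ is small.
\end{proof}

It remains to prove Proposition~\ref{prop:reduce}. For a positive definite matrix $G$ with eigenvalues $e^{2x_1},\dots,e^{2x_n}$ set
$$\Psi(G):=\sum_i(x_i-\bar x)^2\quad\text{and}\quad G[X]:=(I+X)^\top G(I+X),$$
where $\bar x$ is the mean of the $x_i$. The function $\Psi$ is smooth and invariant under scaling and orthogonal conjugation. Diagonalizing $G$ gives
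\begin{equation}\label{eq:first-variation}
\Psi(G[X])=\Psi(G)+\tr(S(G)X)+O(|X|^2),
\end{equation}
where $S(G)$ is the traceless part of $\log G$. The following dichotomy is a version for large dilatation of the one used in \cite{HBL26}. The second case is related to Iwaniec's observation \cite{Iwa98} that the linear dilatation is not rank-one convex.

\begin{lem}\label{lem:dichotomy}
There exists $R=R(n)$ such that every $G_0$ with $\Psi(G_0)\geq R$ has a scale-invariant neighborhood $O$ for which, with some $c>0$, one of the following holds.
\begin{itemize}
\item[(a)] There is a matrix $Y$ such that $\Psi(G[s^2YP])\leq\Psi(G)-cs^2$ for all $G\in O$, $s\in[0,c]$, and $P\in\PP$.
\item[(b)] There are $\xi\in\R^n$ and smooth scale-invariant maps $u,b\colon O\to\R^n$ such that
$$\Psi\big(G\big[(s\cos\theta\;u(G)+s^2\cos2\theta\;b(G))\otimes\xi\big]\big)\leq\Psi(G)-cs^2$$
for all $G\in O$, $s\in[0,c]$, and $\theta\in\R$.
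\end{itemize}
\end{lem}

\begin{proof}
If $S(G_0)$ is invertible then (a) holds with $Y=-S(G_0)^{-1}$, by \eqref{eq:first-variation}. Otherwise $n\geq3$, and we may assume that $G_0$ is diagonal with $\bar x=0$ and
$$x_1=\max x_i=:\alpha,\qquad x_2=0,\qquad x_3=\min x_i=:-\beta.$$
Then $1/n\leq\alpha/\beta\leq n$, and $\alpha,\beta\to\infty$ as $R\to\infty$. We work in the span of the first three coordinates. Let $A:=\operatorname{diag}(e^\alpha,1,e^{-\beta})$ and
$$\mathbf 1:=(1,1,1),\qquad y:=\frac{(\beta,-\alpha-\beta,\alpha)}{\alpha+\beta},\qquad\xi:=A^{1/2}\mathbf 1,\qquad u_0:=A^{-1/2}y.$$
Then $S(G_0)\xi\neq0$ and $\langle u_0,S(G_0)\xi\rangle=0$. The three relevant eigenvalues of $G_0[su_0\otimes\xi]$ are the squares of the singular values of
$$A(s):=A^{1/2}(I+s\,y\otimes\mathbf 1)A^{1/2}.$$
Since $\langle y,\mathbf 1\rangle=0$, the determinant of $A(s)$ is constant and $A(s)^{-1}=A^{-1/2}(I-s\,y\otimes\mathbf 1)A^{-1/2}$. Write the logarithms of the singular values, in decreasing order, as $\alpha+p(s)$, $q(s)-p(s)$, and $-\beta-q(s)$.

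The matrices $e^{-\alpha}A(s)$ and $e^{-\beta}A(s)^{-1}$ are affine in $s$. Up to coefficients tending to $0$ as $R\to\infty$, they equal $(1+sy_1)e_1\otimes e_1$ and $(1-sy_3)e_3\otimes e_3$. The operator norm is smooth near a matrix of rank one. Hence $p'(0)$ and $q'(0)$ are bounded, $p''(0)=-y_1^2+o(1)$, and $q''(0)=-y_3^2+o(1)$. Since $y_1,y_3\geq1/(n+1)$, the function
$$\Psi(G_0[su_0\otimes\xi])-\Psi(G_0)=2\alpha p+2\beta q+p^2+q^2+(q-p)^2$$
has negative second derivative at $s=0$ if $R$ is large.

For $G$ near $G_0$, let $u(G)$ be the component of $u_0$ orthogonal to $S(G)\xi$. Then $\Psi(G[su(G)\otimes\xi])=\Psi(G)-\lambda(G)s^2+O(s^3)$ with $\lambda$ smooth and positive. Let $b(G)$ be the multiple of $S(G)\xi$ with $\langle b(G),S(G)\xi\rangle=\lambda(G)/2$. The left-hand side in (b) is then $\Psi(G)-\lambda(G)s^2/2+O(s^3)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduce}]
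Write $\Psi(\gamma)$ for the value of $\Psi$ on the matrix of $\gamma$ in a $g$-orthonormal basis. Enlarge $R$ so that $\Psi(\gamma)>R$ implies $H(g,\gamma)>10$, and choose $H_0$ so that $\Psi(\gamma)\leq R+2$ implies $H(g,\gamma)\leq H_0$. Let $R'=R'(n,\Lambda')\geq R+2$ be an upper bound for $\Psi(\gamma)$. It suffices to find $c_1=c_1(n,R')>0$ and a map $\psi$ with all the required properties, except that the bound by $H_0$ is replaced by
\begin{equation}\label{eq:round}
\Psi(\psi^*\gamma)\leq\max\{\Psi(\gamma)-c_1,R+2\}\quad\text{on }\Omega_{T'}.
\end{equation}
Indeed, we can then repeat the construction $\lceil R'/c_1\rceil$ times. The metric is never changed on the open set $\{H(g,\gamma)<10\}$.

The set $\{R\leq\Psi\leq R'\}$ is compact up to scaling. Cover it by finitely many sets $O$ from Lemma~\ref{lem:dichotomy}, with a common constant $c\leq1$ and, after shrinking, with $u$ and $b$ smooth up to the boundary. Choose $\eps>0$ so that, for each $G_0$ in this set, all $G$ with $e^{-\eps}G_0\leq G\leq e^\eps G_0$ lie in a single $O$.

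For a small $\beta>0$, take a Whitney family of balls $B_i=B(z_i,\varrho_i)$ with $\varrho_i=\beta r_T(z_i)$ such that the balls $\frac12B_i$ cover $\Omega_T$. It splits into $m=m(n)$ subfamilies of disjoint balls. On $B_i$ we use a normalized chart at $z_i$, and we fix a cutoff $\chi_i$ supported in $\frac34B_i$ and equal to $1$ on $\frac12B_i$. By \eqref{eq:gamma}, the matrices of $g$ and $\gamma$ are constant on $B_i$ up to a factor $1+O(\beta)$. Discard the balls which do not meet $\{\Psi(\gamma)\geq R+1\}$. For small $\beta$ the others lie in $\{\Psi(\gamma)>R\}$. Assign to each of them the set $O$ belonging to $\gamma(z_i)$, and with it a type, (a) or (b).

Splitting each subfamily by type gives $2m$ families. We treat them one after the other, beginning with those of type (b). In each step we pull back the current metric $\tilde\gamma$ by a map $\tilde\psi$ which is the identity outside the balls of the family. The amplitude $s>0$ is fixed below.

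\emph{Type (b).} Here $|\Gamma(\tilde\gamma,g)|_g\leq A/r_T$ on $\Omega_T$, with $A$ determined by the previous steps. Let $G$ be a mollification of the matrix of $\tilde\gamma$ at a small fixed multiple of $\varrho_i$. On $B_i$ set
$$\tilde\psi(x):=x+\frac{\varrho_i}\omega\Big(s\chi_i\sin\theta\;u(G)+\frac{s^2\chi_i^2}2\sin2\theta\;b(G)\Big),\qquad\theta=\frac\omega{\varrho_i}\langle\xi,x\rangle.$$
As $\omega\to\infty$, the displacement is $o(\varrho_i)$, and $D\tilde\psi-I$ differs by $o(1)$ from the matrix in Lemma~\ref{lem:dichotomy}(b) with amplitude $s\chi_i$, uniformly in $i$. For fixed $\omega$, the new metric satisfies the same kind of bound as $\tilde\gamma$, with a larger $A$.

\emph{Type (a).} Here $\tilde\gamma$ is $t$-regular for some $t\geq T$ determined by the previous steps. Proposition~\ref{prop:field}, used in the chart, gives a level $t'\geq t$ and a $2$-Lipschitz field $v$ with $|v|\leq\delta r_t$ such that $\dist(Dv,\PP)\leq\delta$ and $|D^2v|\leq1/r_{t'}$ on $\Omega_{t'}\cap B_i$. On $B_i$ set
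$$\tilde\psi(x):=x+s^2\chi_i(x)^2\,Yv(x).$$
As $\delta\to0$, the displacement is $o(r_t)$ and $D\tilde\psi=I+s^2\chi_i^2YDv+o(1)$, uniformly in $i$. The new metric is regular at a controlled level, which we take to be at least $t'$.

In both cases $\tilde\psi-\id$ is $Cs$-Lipschitz in the chart, where $C=C(n,R')$, and the matrices $\tilde\gamma(\tilde\psi(x))$ and $\tilde\gamma(x)$ agree up to a factor $1+o(1)$. Choose $s=s(n,R')\leq c$ so small that each $\tilde\psi$ is a $2$-biLipschitz homeomorphism and that all $2m$ steps together change the metric, on the current level set, by a factor of at most $e^{\eps/2}$. Then Lemma~\ref{lem:dichotomy} applies in every step.

Next choose $\beta$, and then successively the mollification scales and the parameters $\omega$ and $\delta$, so that the errors in $\Psi$ are at most $cs^2/4m$ in each step. A step then changes $\Psi$ on $B_i$, within the new level set, by at most $-cs^2\chi_i^2+cs^2/4m$. Every point with $\Psi(\gamma)\geq R+1$ has $\chi_i=1$ for some retained ball. The composition $\psi$ of the $2m$ maps therefore satisfies \eqref{eq:round} with $c_1=cs^2/2$. It is $4^m$-biLipschitz, and it is smooth on the final level set because each step preserves the level set of the preceding one.
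\end{proof}

\section{Stopping times for smoothings}\label{sec:stopping}

Let $(h_k)$ be a smoothing of bounded mean dilatation, and write $\vol_k$ and $\dist_k$ for the volume and distance of $h_k$. Constants in this section depend only on the \emph{data}, that is, on $n$, $\Lambda$, and the bound in \eqref{eq:mean}, unless stated otherwise.

\begin{prop}\label{prop:generations}
There exists $\Lambda_1$ depending only on the data, and for every $\theta>0$ there exists $\Lambda'$ depending only on the data and $\theta$, with the following property. For every $N\geq1$ there are smooth $\Lambda_1$-tame metrics $\gamma_0=h_0,\gamma_1,\dots,\gamma_N=h_{N-1}$, Borel sets $E_0\supset\dots\supset E_N=\emptyset$, and smooth functions $\rho_j>0$ such that, for $0\leq j<N$:
\begin{enumerate}
\item $\gamma_{j+1}\geq4^jh_0$ and $\gamma_j\leq\Lambda_1^2\gamma_{j+1}$, and $\gamma_j=\gamma_{j+1}$ outside $E_j$. Moreover, $E_j$ contains the $\Lambda_1^{-1}$-neighborhood of $E_{j+1}$ with respect to $\gamma_{j+1}$.
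\item The metric $\bar\gamma_j:=\rho_j^{-2}\gamma_j$ satisfies $\bar\gamma_j\leq\gamma_{j+1}$ and is $\Lambda'$-close to $\gamma_{j+1}$. Moreover, $|d\log\rho_j|_{\gamma_{j+1}}\leq\Lambda_1$.
\item If $S\subset E_{j+1}$ is $1$-separated for $\gamma_{j+1}$ and lies in a unit ball of $\gamma_j$, then $\sum_{x\in S}\rho_j(x)^n\leq\theta$.
\end{enumerate}
\end{prop}

We begin with two observations. The trace of $\Gamma(h_{i+1},h_i)$ has $h_l$-norm at most $C2^{i-l}$ for $i\leq l$. Summing over $i$ gives
\begin{equation}\label{eq:harnack}
\big|d\log(d\vol_k/d\vol_l)\big|_{h_l}\leq C\qquad\text{for }k\leq l.
\end{equation}
In particular, $\vol_kB_l(z,5)\leq C\vol_kB_l(z,1)$. Furthermore, from any family of balls $B_l(z,1)$ one can select, in order of increasing $l$, a disjoint subfamily such that each $B_l(z,1)$ meets a selected ball $B_{l'}(z',1)$ with $l'\leq l$. Then $B_l(z,r)\subset B_{l'}(z',r+2)$ for all $r$. We call this a Vitali subfamily.

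The next lemma is a variant of Gehring's lemma \cite{Geh73}.

\begin{lem}\label{lem:gehring}
There exist $p>1$ and $C$ such that $\vol_k(\{K_k>t\}\cap B_k(x,4))\leq Ct^{-p}$ for all $k$, $x$, and $t>0$.
\end{lem}

\begin{proof}
Let $\mu:=e^{-A\dist_k(x,\cdot)}\vol_k$, with $A$ so large that \eqref{eq:mean} gives $\int K_k\,d\mu\leq C$. By \eqref{eq:harnack}, the density of $\mu$ with respect to $\vol_l$ is constant up to a bounded factor on $B_l(z,3)$, for every $l\geq k$.

Let $t\geq1$. For $y\in\{K_k>t\}$ let $l(y)$ be the least $l\geq k$ such that $K(h_l,h_k)>t$ at some point $z(y)\in B_l(y,1)$. Then $l(y)>k$, and $B_{l(y)}(z(y),1)\subset\{K_k>t\}$. Submultiplicativity gives $K_k(y)\leq tK_i(y)$ whenever $k\leq i<l(y)$. If the balls $B_{l_\alpha}(z_\alpha,1)$ form a Vitali subfamily, then by \eqref{eq:mean}
\begin{align*}
\int_{\{K_k>t\}}K_k\,d\mu&\leq t\sum_\alpha\int_{B_{l_\alpha}(z_\alpha,3)}K_{l_\alpha-1}\,d\mu\\
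&\leq Ct\sum_\alpha\mu(B_{l_\alpha}(z_\alpha,1))\leq Ct\,\mu\{K_k>t\}.
\end{align*}
The function $J(t):=\int_t^\infty\mu\{K_k>t'\}\,dt'$ thus satisfies $J(t)\leq-CtJ'(t)$ almost everywhere. Hence $J(t)\leq J(1)t^{-1/C}$, and the lemma follows since $t\mu\{K_k>2t\}\leq J(t)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:generations}]
Call a Borel function $\kappa\colon M\to\{0,\dots,N\}$ \emph{slow} if $\kappa(x)\leq k$ implies $\kappa\leq k+1$ on $B_k(x,1)$. In this case $|\kappa-\kappa(x)|\leq1$ on $B_{\kappa(x)}(x,1)$, and the sets $\{\kappa<k\}$ and $\{\kappa>k\}$ have $h_k$-distance at least $2$. Choose smooth functions $\chi_k\colon M\to[0,1]$ which vanish on the first set, equal $1$ on the second, and satisfy $|d\chi_k|_{h_k}\leq1$. Define
$$h_\kappa:=h_0+\sum_{k=1}^{N-1}\chi_k\,(h_k-h_{k-1}).$$
If $k=\kappa(x)$, then $h_\kappa$ is $C$-close to $h_k$ on $B_k(x,1)$. Hence $h_\kappa$ is $C$-tame, and $B_k(x,1)$ contains the $h_\kappa$-ball of radius $c$ around $x$. If $k\geq1$ then $h_\kappa\geq h_{k-1}$ at $x$.

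Fix a large $t$ and set $\kappa_0:=0$. Given the slow function $\kappa_j$, let $\tau_j(x)$ be the least $l$ with $\kappa_j(x)\leq l<N$ and $K(h_l,h_{\kappa_j(x)})(x)>t$, and let $\tau_j(x):=N$ if there is none. Let $\kappa_{j+1}$ be the largest slow function below $\tau_j$. Explicitly, $\{\kappa_{j+1}\leq k+1\}$ is the union of $\{\tau_j\leq k+1\}$ and the open $1$-neighborhood of $\{\kappa_{j+1}\leq k\}$ with respect to $h_k$. Consequently, if $\kappa_{j+1}(x)<N$, then there is a point $z$ with
\begin{equation}\label{eq:source}
l:=\tau_j(z)\leq\kappa_{j+1}(x)\quad\text{and}\quad\dist_l(x,z)<2.
\end{equation}
The function $\min\{\kappa_j+1,N\}$ is slow and lies below $\tau_j$, hence below $\kappa_{j+1}$. In particular, $\kappa_j\geq j$. Set $\gamma_j:=h_{\kappa_j}$ and $E_j:=\{\kappa_j<N\}$. If $k=\kappa_{j+1}(x)<N$, then $\kappa_j(x)\leq k-1$ and so $B_k(x,1)\subset E_j$. This gives the last assertion of (i), and the others follow from the properties of $h_\kappa$.

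To prove (ii), fix $x$ and set $k=\kappa_j(x)$ and $l=\kappa_{j+1}(x)$. Since $l\leq\tau_j(x)$, we have $K(h_i,h_k)\leq Ct$ and $H(h_l,h_i)\leq Ct^2$ at $x$, for $k\leq i\leq l$. Thus $K(\gamma_{j+1},\gamma_j)\leq C_0t$ for some $C_0$. By \eqref{eq:gamma},
$$|\Gamma(\gamma_j,\gamma_{j+1})|_{\gamma_{j+1}}\leq Ct^2\sum_{i=k}^l2^{i-l}\leq Ct^2,$$
while the trace of this tensor is bounded independently of $t$, as in \eqref{eq:harnack}. Define $\rho_j$ by
$$\rho_j^n:=C_0t\;d\vol_{\gamma_j}/d\vol_{\gamma_{j+1}}.$$
The singular values of the identity from $\gamma_{j+1}$ to $\bar\gamma_j$ are then at most $1$ and have product $1/C_0t$. This proves (ii), with $\Lambda'$ depending on $t$.

For (iii) we may assume, at the cost of a bounded factor, that $S\subset B_k(x_0,1)$ with $k=\kappa_j(x_0)$. Set $k_0:=\max\{k-2,0\}$. For $x\in S$ choose $z$ and $l$ as in \eqref{eq:source}. Since $\kappa_j(z)<l$, we have $x\in B_{\kappa_j(z)}(z,1)$ and hence $|\kappa_j(z)-k|\leq2$. It follows that $k_0<l$ and $K(h_l,h_{k_0})(z)>t/C$. Therefore
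$$B_l(z,1)\subset\{K_{k_0}>t/C\}\cap B_{k_0}(x_0,4).$$
The $\gamma_{j+1}$-balls of a small fixed radius around the points $x\in S$ are disjoint. Each of them lies in the corresponding ball $B_l(z,3)$ and has $\vol_{k_0}$-measure at least $c\rho_j(x)^n/t$. Passing to a Vitali subfamily of the balls $B_l(z,1)$ and using \eqref{eq:harnack} and Lemma~\ref{lem:gehring}, we obtain
$$\sum_{x\in S}\rho_j(x)^n\leq Ct\,\vol_{k_0}\big(\{K_{k_0}>t/C\}\cap B_{k_0}(x_0,4)\big)\leq Ct^{1-p}.$$
This is at most $\theta$ if $t$ is large.
\end{proof}

\section{Proofs of parametrization results}\label{sec:proofs}

We now combine the results of the last two sections.

\begin{proof}[Proof of Theorem~\ref{thm:qc}]
Let $\Lambda_1$ be as in Proposition~\ref{prop:generations} and let $t_*=t_*(n,\Lambda_1)$. We may assume that $\delta\leq1/\Lambda_1$. Since $N$ and $\delta$ are arbitrary, it suffices to construct a map from $(M,\gamma_N)$ to $(M,\gamma_0)$ with displacement at most $4\delta$. No constant below depends on $N$. Let $\lambda\geq2$ be a number, to be fixed in Step 3 in terms of $n$ and $\Lambda_1$.

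\emph{Step 1: from fine to coarse scales.} Apply Proposition~\ref{prop:generations} with a small $\theta$. We construct weights $w_j$ on $(M,\gamma_j)$ which vanish outside $E_j$, starting with $w_N:=0$. Given $w_{j+1}$, let $\Phi_j$ be the map from Theorem~\ref{thm:transfer} for $g=\gamma_{j+1}$, $\bar g=\bar\gamma_j$, and $w=w_{j+1}$, with constants $L$ and $T$. Set
\begin{equation}\label{eq:weights}
w_j:=c_0\mathbf 1_{E_j}+\lambda\,w_{j+1}\circ\Phi_j^{-1},
\end{equation}
where $1/2c_0$ bounds the volume of unit balls of $\Lambda_1$-tame metrics. Outside $E_j$, the map $\Phi_j$ is the identity and $w_j$ vanishes.

Let $B$ be a unit ball of $\gamma_j$. Then $\Phi_j^{-1}(B)\subset2B$. Let $S$ be a maximal subset of $E_{j+1}\cap2B$ which is $1$-separated for $\gamma_{j+1}$. By Theorem~\ref{thm:transfer}(iii) and Proposition~\ref{prop:generations},
\begin{align*}
\int_Bw_{j+1}\circ\Phi_j^{-1}\,d\vol_{\gamma_j}&=\int_{\Phi_j^{-1}(B)}w_{j+1}\,(\rho_j\circ\Phi_j)^n\,d\vol_{\Phi_j^*\bar\gamma_j}\\
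&\leq C\sum_{x\in S}\rho_j(x)^n\leq C\theta,
\end{align*}
where $C$ depends only on $n$ and $\Lambda_1$. We choose $\theta:=1/(2C\lambda)$. Then $w_j$ is a weight.

\emph{Step 2: comparison of level sets.} Let $\eps>0$ be small. We denote by $\Omega^j_t$ and $r_t^j$ the level sets and distance functions of the weight $\eps w_j$ on $(M,\gamma_j)$, and regularity refers to this weight from now on. We claim that there are $C_1,C_2$, depending only on $n$ and $\Lambda_1$, such that the following holds for sufficiently small $\eps$, provided $T_2:=\lambda/C_2\geq t_*$. If $G$ is a $T_2$-regular metric with $H(\gamma_j,G)\leq H_0$ on $\Omega^j_{T_2}$, then $\Phi_j^*G$ is defined and smooth on $\Omega:=\Omega^{j+1}_{t_*}$, and there
\begin{equation}\label{eq:claim}
H(\gamma_{j+1},\Phi_j^*G)\leq H_0^2\quad\text{and}\quad|\Gamma(\Phi_j^*G,\gamma_{j+1})|_{\gamma_{j+1}}\leq C_1/r^{j+1}_{t_*}.
\end{equation}

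Set $\gamma':=\Phi_j^*\gamma_j=(\rho_j\circ\Phi_j)^2\Phi_j^*\bar\gamma_j$. On $\Omega_T(w_{j+1})$ we have $H(\gamma_{j+1},\gamma')\leq H_0$ and $|\Gamma(\gamma',\gamma_{j+1})|\leq A/r_T$, where $r_T$ belongs to $w_{j+1}$ and $A$ does not depend on $\eps$. Since $\Omega=\Omega_{t_*/\eps}(w_{j+1})$, Lemma~\ref{lem:thin} shows that, for small $\eps$,
\begin{equation}\label{eq:flat}
|\Gamma(\gamma',\gamma_{j+1})|_{\gamma_{j+1}}\leq\frac1{10r}\quad\text{on every $\gamma_{j+1}$-ball }B=B(x,r)\subset\Omega.
\end{equation}
By \eqref{eq:gamma}, there is a number $\sigma\leq\Lambda_1L$ such that $\gamma'$ is comparable to $\sigma^2\gamma_{j+1}$ on $B$, with constants depending only on $n$. Thus $\Phi_j(B)$ lies between the $\gamma_j$-balls of radii $c\sigma r$ and $C\sigma r$ around $\Phi_j(x)$, and the Jacobian of $\Phi_j$ on $B$ is comparable to $\sigma^n$. For small $\eps$ we have $C\sigma r\leq1$.

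If $B$ is $t_*$-heavy, then by \eqref{eq:weights} the larger of these two balls is $\lambda/C_2$-heavy, for a suitable $C_2$. Hence $\Phi_j(\Omega)\subset\Omega^j_{T_2}$, and the first estimate in \eqref{eq:claim} follows. For $x\in\Omega$ and $r=r_{t_*}^{j+1}(x)$ we further obtain $r^j_{T_2}(\Phi_j(x))\geq c\sigma r$. So the tensor $\Gamma(\Phi_j^*G,\gamma')$ has $\gamma'$-norm at most $C/\sigma r$ at $x$, and hence $\gamma_{j+1}$-norm at most $C/r$. Together with \eqref{eq:flat} this proves the claim.

\emph{Step 3: from coarse to fine scales.} A metric satisfying \eqref{eq:claim} is $T_1$-regular for some $T_1=T_1(n,\Lambda_1)$. Proposition~\ref{prop:reduce}, for dilatation $H_0^2$ and level $T_1$, yields a biLipschitz constant $L_1$ and a level $T_2$, both depending only on $n$ and $\Lambda_1$. We now fix $\lambda:=C_2T_2$, enlarging $T_2$ if necessary. This determines $\theta,\Lambda',L,T$, and then $\eps$.

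We construct homeomorphisms $f_j$ such that $f_j^*h_0$ is $T_2$-regular and satisfies $H(\gamma_j,f_j^*h_0)\leq H_0$ on $\Omega^j_{T_2}$. Let $f_0:=\id$. Given $f_j$, Step 2 allows us to apply Proposition~\ref{prop:reduce} to $\Phi_j^*f_j^*h_0$. We obtain an $L_1$-biLipschitz homeomorphism $\psi_{j+1}$ of $(M,\gamma_{j+1})$, equal to the identity outside $\Omega^{j+1}_{T_1}$, such that
$$f_{j+1}:=f_j\circ\Phi_j\circ\psi_{j+1}$$
has the required properties. For small $\eps$, the map $\psi_{j+1}$ moves points by at most $\delta$ with respect to $\gamma_{j+1}$. Since $\gamma_{j+1}\geq4^jh_0$, the map $f_N$ moves points by at most $4\delta$ with respect to $h_0$.

\emph{Step 4: the dilatation of $f_N$.} All maps involved are biLipschitz, so we may ignore null sets. Let $x_N\in M$ and define $x_j:=\Phi_j(\psi_{j+1}(x_{j+1}))$. Let $i\geq1$ be the largest index with $x_i\in\Omega^i_{T_1}$, or $i=0$ if there is none. By \eqref{eq:claim}, and because $\psi_i$ preserves $\Omega^i_{T_1}$, the map $f_i\colon(M,\gamma_i)\to(M,h_0)$ has linear dilatation at most $L_1^2H_0^2$ at $x_i$.

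For $j>i$, the map $\psi_j$ fixes $x_j$ and has differential $I$ there, and $w_j(x_j)\leq T_1/\eps$. If moreover $x_j\in E_j$, then \eqref{eq:weights} gives
$$c_0\lambda^{j-i-1}\leq w_{i+1}(x_{i+1})\leq T_1/\eps.$$
Hence there is a constant $m$ such that $x_j\notin E_j$ for all $j>i+m$. For these $j$, the differential of $\Phi_j\colon(M,\gamma_{j+1})\to(M,\gamma_j)$ at $x_{j+1}$ is an isometry. Each of the at most $m+1$ remaining maps $\Phi_j$ with $j\geq i$ has linear dilatation at most $L^2\Lambda'$. Therefore
$$H(\gamma_N,f_N^*h_0)\leq L_1^2H_0^2\,(L^2\Lambda')^{m+1}$$
almost everywhere, as required.
\end{proof}

The passage from quasiconformal to quasisymmetric maps is the standard modulus argument of \cite{HK98}, also used in \cite{BK02} and \cite{LW20}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $X=(M,d)$ has a smoothing of bounded mean dilatation. Write $|p-q|$ for the distance of $h_0$. By tameness, there are $c,c_0>0$ and closed coordinate balls $D_k(x)$ with $B_k(x,c)\subset D_k(x)\subset B_k(x,1)$ such that the continuum $D_k'(x):=M\setminus\operatorname{int}D_k(x)$ has $h_0$-diameter at least $c_0$. Let $F_N$ be given by Theorem~\ref{thm:qc} with $\delta=c_0/4$, and set $u_N:=F_N^{-1}$. We claim that there is $A\geq1$, independent of $N$, such that
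\begin{equation}\label{eq:weak}
|p-q|\leq|p-p'|\quad\Longrightarrow\quad d(u_Np,u_Nq)\leq A\big(d(u_Np,u_Np')+a^N\big).
\end{equation}

Let $x,y,x'$ be the images of $p,q,p'$ and suppose that the ratio of $d(x,y)$ to $d(x,x')+a^N$ is large. By Definition~\ref{def:smoothing}, there are $k<l\leq N$ with $y\in D_k'(x)$ and $x'\in D_l(x)$, where $l-k$ tends to infinity with this ratio. Choose $k_0$ with $2^{1-k_0}\leq c$. The rings $R_i:=B_i(x,2)\setminus B_i(x,1)$ with $k+k_0\leq i\leq l$ are disjoint. Let $m$ be their number. Every curve from $D_l(x)$ to $D_k'(x)$ has $h_i$-length at least $1$ in $R_i$. On $R_i$, let $m\varrho$ be the norm of the differential of the identity from $h_N$ to $h_i$, and let $\varrho=0$ elsewhere. Then the $h_N$-modulus of these curves is at most
$$\int\varrho^n\,d\vol_N=m^{-n}\sum_i\int_{R_i}K(h_N,h_i)\,d\vol_i\leq Cm^{1-n}.$$
On the other hand, the continua $F_N(D_l(x))$ and $F_N(D_k'(x))$ have distance at most $|p-q|$ and diameters at least $|p-p'|$ and $c_0/2$, respectively. The Loewner property of $(M,h_0)$ and Theorem~\ref{thm:qc} thus give an upper bound for $m$. This proves \eqref{eq:weak}.

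The maps $u_N$ are asymptotically equicontinuous. Indeed, given $\eps>0$, choose $m$ so that among any $m$ points of $X$ two are at distance less than $\eps$. Given $p$, choose $p_1,\dots,p_m$ with $|p-p_i|=3^{-i}\diam M$, and then $i<j$ with $d(u_Np_i,u_Np_j)<\eps$. If $|p-q|\leq3^{-m}\diam M$, then $|p-q|\leq|p-p_j|\leq|p_j-p_i|$. Two applications of \eqref{eq:weak} give $d(u_Np,u_Nq)\leq A^2(\eps+2a^N)$.

A subsequence of $(u_N)$ therefore converges uniformly to a continuous surjection $u\colon M\to X$ which satisfies \eqref{eq:weak} without the term $a^N$. A fiber of $u$ with more than one point would be open and closed, so $u$ is a homeomorphism. By Definition~\ref{def:smoothing}, the space $X$ is doubling. Hence $u$ is quasisymmetric.

Conversely, identify $X$ with $M$ so that the identity $(M,g)\to X$ is quasisymmetric, and scale $X$ to have diameter $2$. Let $s_k(x)$ be the supremum of those $s$ for which $B_g(x,s)$ has diameter at most $a^k$ in $X$. The function $s_k$ is positive and $1$-Lipschitz. By the standard distortion estimates for quasisymmetric maps of connected spaces \cite[Chapters 10 and 11]{Hei01}, we have $8s_{k+1}\leq s_k\leq Cs_{k+1}$ if $a$ is small. Moreover, balls of $g$ of radius comparable to $s_k(x)$ around $x$ lie between balls of $X$ of radii comparable to $a^k$. Choose smooth $2$-Lipschitz functions $\tilde s_k$ with $s_k/2\leq\tilde s_k\leq2s_k$. Then $h_k:=\tilde s_k^{-2}g$ is a smoothing with $K_k\equiv1$.
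\end{proof}

The applications rest on the following observation.

\begin{lem}\label{lem:volume}
Let $(h_k)$ be a smoothing. Suppose there are $b\in(0,1)$ and $C$ such that, for all $k\leq l$ and $x$,
$$h_k\leq Cb^{2(l-k)}h_l\quad\text{and}\quad\vol_lB_k(x,1)\leq Cb^{n(k-l)}.$$
Then $(h_k)$ has bounded mean dilatation.
\end{lem}

\begin{proof}
Fix $k$ and set $W_l:=b^{n(l-k)}\,d\vol_l/d\vol_k$. The first hypothesis gives $K(h_l,h_k)\leq CW_l$ and $W_l\leq CW_N$ for $k\leq l\leq N$. By \eqref{eq:harnack}, whose proof did not use \eqref{eq:mean},
$$\max_{k\leq l\leq N}\ \sup_{B_l(y,1)}K(h_l,h_k)\leq CW_N(y).$$
By the second hypothesis, the integral of $W_N$ over $B_k(x,1)$ with respect to $\vol_k$ is bounded. Let $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
The points of a maximal subset of $B_k(x,1)$ which is $2$-separated for $h_l$ are the centers of disjoint balls of $X$ of radius $a^l/\Lambda$, contained in $B_X(x,2\Lambda a^k)$. By Ahlfors regularity there are at most $Ca^{n(k-l)}$ of them. Thus Lemma~\ref{lem:volume} applies with $b=a$, and Theorem~\ref{thm:main} gives the result.
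\end{proof}

Notice that every sequence $(h_k)$ with properties (i) and (ii) of Definition~\ref{def:smoothing} is a smoothing of some metric on $M$, with $a=1/2$. Indeed, for $x\neq y$ set $q(x,y):=2^{-k}$, where $k$ is the least index with $\dist_k(x,y)\geq1$. Then $q(x,z)\leq2\max\{q(x,y),q(y,z)\}$, so $q$ is comparable to a metric by Frink's lemma \cite{Fri37}.

\begin{proof}[Proof of Theorem~\ref{thm:hadamard}]
Fix $o\in Y$. Identify the spheres around $o$ and the boundary $\partial_\infty Y$ with $S^n$ by means of the rays from $o$, and let $h_k$ be the induced metric on the sphere of radius $k+1$. We check that this is a smoothing of the visual metric $e^{-(\cdot|\cdot)_o}$ of \cite{Bou95}, with $a=1/e$.

By the Rauch comparison theorem, the shape operator $S$ of the spheres of radius at least $1$ satisfies $I\leq S\leq CI$. Hence $e^2h_k\leq h_{k+1}\leq Ch_k$, and the $h_k$ have uniformly bounded curvature. A closed curve of length $\ell$ in $Y$ has curvature at least $2/\ell$ somewhere, so the spheres contain no short closed geodesics. Their injectivity radii are thus bounded below, and they are uniformly tame.

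Differentiating the Riccati equation shows that $\Theta(U,V,W):=\langle(\nabla_US)V,W\rangle$, evaluated on parallel unit fields orthogonal to a ray, satisfies
$$\Theta'=-\Theta(S\cdot,\cdot,\cdot)-\Theta(\cdot,S\cdot,\cdot)-\Theta(\cdot,\cdot,S\cdot)+O(1).$$
Since $S\geq I$, the tensor $\Theta$ is bounded. It controls the radial derivative of the Levi-Civita connections of the spheres, so $h_{k+1}$ is uniformly close to $h_k$. Finally, by comparison with $\mathbb H^2$, two rays with Gromov product $r$ are at distance at most $Ce^{r'-r}$ at times $r'\leq r$, and at distance at least $2(r'-r)$ at times $r'\geq r$. For nearby points on a sphere, the intrinsic and extrinsic distances are comparable. This gives property (iii) of a smoothing.

The part of the cone over $B_k(x,1)$ between the radii $l+1$ and $l+2$ lies in a ball of radius $l-k+2$. Therefore
\begin{equation}\label{eq:growth}
\vol_lB_k(x,1)\leq Ca^{Q(k-l)}.
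\end{equation}
If $Q=n$, then Lemma~\ref{lem:volume} and Theorem~\ref{thm:main} show that $\partial_\infty Y$ is quasisymmetric to $S^n$.

Now let $m>Q$. Since $Q\geq n$, we have $m>n$. The metrics $g_k:=a^{2k}h_k$ increase. Choose a metric $g$ on $S^m$ for which a closed neighborhood of $S^n$ is the product $(S^n,g_0)\times\{z\in\R^{m-n}:|z|\leq1\}$. Let $\chi$ be a cutoff with $\chi(z)=1$ for $|z|\leq a$ and $\chi(z)=0$ for $|z|\geq1$. Define increasing metrics on $S^m$ by
$$g_k':=g+\sum_{i=0}^{k-1}\chi(z/a^i)\,(g_{i+1}-g_i),$$
and set $h_k':=a^{-2k}g_k'$. On $\{|z|\leq a^k\}$ we have $g_k'=g_k+dz^2$, and outside this set $g'_l=g'_k$ for all $l\geq k$. Where $|z|$ is comparable to $a^i$ with $i\leq k$, the metric $a^{-2i}g_k'$ is uniformly close to $h_i+a^{-2i}dz^2$. So $(h_k')$ has properties (i) and (ii) of Definition~\ref{def:smoothing} and is a smoothing of a metric $d'$ on $S^m$. By \eqref{eq:growth}, the $g_l'$-volume of a unit ball of $h_k'$ is at most
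$$Ca^{km}+C\sum_{i=k}^la^{i(m-n)}a^{in}a^{Q(k-i)}\leq Ca^{km}.$$
Lemma~\ref{lem:volume}, with $b=1/e$, and Theorem~\ref{thm:main} show that $(S^m,d')$ is quasisymmetric to the round sphere. The unit ball of $h_k'$ around $x\in S^n$ meets $S^n$ exactly in $B_k(x,1)$. Hence the restriction of $d'$ to $S^n$ is comparable to a power of the visual metric, and $\partial_\infty Y$ embeds quasisymmetrically into $S^m$.

Finally, a quasisymmetric homeomorphism, respectively embedding, between the boundaries of Hadamard manifolds of pinched negative curvature extends to a quasi-isometry, respectively a quasi-isometric embedding, see \cite{BS00} and \cite[Chapter 7]{BuS07}.
\end{proof}

We end by showing that the integrability in \eqref{eq:mean} cannot be lowered.

\begin{example}\label{ex:sharp}
Let $n\geq3$, and write points of $M=\R^n/\mathbb Z^n$ as $(x,y,z)$ with $z\in\R^{n-2}/\mathbb Z^{n-2}$. The metrics
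$$h_k:=16^k\big(dx^2+s_k^{2/(n-1)}dy^2+dz^2\big),\qquad s_k:=(\sin^2\pi x+16^{-k})^{1/2},$$
form a smoothing of a space $X$. The functions $K_k$ are uniformly bounded in weak $L^1$ on the unit balls of $h_k$, but $X$ is not quasisymmetric to $M$.
\end{example}

Indeed, properties (i) and (ii) of a smoothing follow from $s_k/4\leq s_{k+1}\leq s_k$ and $|s_k'|\leq\pi4^ks_k$. Since $K(h_l,h_k)=s_k/s_l$, we have $K_k\leq C(1+4^{-k}/|\sin\pi x|)$, which gives the weak $L^1$-bound.

Suppose that $f\colon X\to M$ is quasisymmetric. Consider the circles on which $x=j4^{-N}$, with $1\leq j\leq4^N/2$, and $z$ is a point of the grid of mesh $4^{-N}$. Each of them is covered by at most $C4^N(j4^{-N})^{1/(n-1)}$ unit balls of $h_N$, and all these balls together have bounded overlap. The image of each circle is non-contractible and so has diameter at least $c$. By quasisymmetry, the image of each ball $B$ has volume at least $c(\diam f(B))^n$. By H\"older's inequality, the images of the balls covering one circle have total volume at least $c4^{N(2-n)}/j$. Summing over the circles gives $\vol M\geq c\sum_j1/j$, which is impossible for large $N$.

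\end{document}
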